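\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,enumerate,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newenvironment{proof}{\par\noindent{\it Proof. }}{\hfill$\Box$\par\medskip}
\newcommand{\floor}[1]{\left\lfloor{#1}\right\rfloor}
\newcommand{\ceiling}[1]{\left\lceil{#1}\right\rceil}

\title{Free Sets and Grid Sizes of Planar Straight-Line Drawings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study two extremal questions on straight-line drawings of planar graphs.
(1) Every $n$-vertex planar graph has $\Omega(n^{0.8})$ vertices that can be
drawn on any given set of that many points. The previous bound, obtained from
canonical orderings, was $\Omega(\sqrt n)$. We prove that the optimal exponent
equals the shortness exponent of $3$-connected cubic planar graphs. As a
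consequence, every planar graph can be untangled with $\Omega(n^{0.4})$ vertices
kept in place.
(2) Some $n$-vertex plane triangulations need a grid with a side of length
$\frac34n-O(1)$. This refutes the conjecture that a
$\ceiling{2n/3}\times\ceiling{2n/3}$ grid always suffices, and shows that a grid
accommodating all $n$-vertex plane graphs has area at least $\frac12n^2-O(n)$.
\end{abstract}

\section{Introduction}
Canonical orderings~\cite{FPP}, realizers~\cite{Schnyder}, and the orderly
spanning trees of Chiang, Lin, and Lu~\cite{CLL}, which extend both, are the
standard tools for drawing planar graphs. Tools of this family give the best
known answers to two basic questions: how many vertices can be placed at
prescribed points, and how small the underlying grid can be. This paper improves
the lower bound for each question. Throughout, a {\em drawing} places the
vertices at distinct points and represents the edges by straight segments without
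crossings. A drawing of a {\em plane} graph must also respect its embedding,
including the external face.

\subsection{Result 1}
A sequence $v_1,\ldots,v_s$ of vertices of a planar graph $G$ is {\em free} if,
for all reals $x_1<\cdots<x_s$ and $y_1,\ldots,y_s$, some drawing of $G$ has each
$v_i$ at $(x_i,y_i)$. A set is {\em free} if one of its orderings is. Dujmovi\'c,
Frati, Gon\c{c}alves, Morin, and Rote~\cite{DFGMR} showed that the free sets are
exactly the sets that are collinear in some drawing.

Bose {\em et al.}~\cite{Bose} applied Dilworth's theorem to a canonical ordering
to find a free set of size $\Omega(\sqrt n)$ in any $n$-vertex planar graph; see
also~\cite{Utility}. To our knowledge, this has remained the best general bound,
and improving it is an open problem in the survey~\cite{Survey}. Linear bounds
are known for planar graphs of treewidth at most three and for $3$-connected
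cubic planar graphs~\cite{DaLozzo}.

The known obstruction comes from cycles of the dual graph. Let $c_N$ be the
minimum, over all $3$-connected cubic planar graphs with $N$ vertices, of the
length of a longest cycle. The {\em shortness exponent} of these graphs is
\[
  \sigma=\liminf_{N\to\infty,\ N\text{ even}}\frac{\log c_N}{\log N}.
\]
It is known that $0.8\le\sigma<0.986$~\cite{LYZ,GW}. Ravsky and
Verbitsky~\cite{RV} proved that no exponent above $\sigma$ can be guaranteed for
free sets. In the closest earlier work, Dujmovi\'c and Morin~\cite{DM} turned a
dual cycle of length $\ell$ into a free set of size $\Omega(\ell/\Delta^4)$, where
$\Delta$ is the maximum degree. Their bound $\Omega(n^{0.8}/\Delta^4)$ improves on
$\sqrt n$ only if $\Delta=o(n^{0.075})$.

Our main result, Theorem~\ref{thm:free}, closes the gap between the exponents:
{\em any $k$ vertices of any planar graph include a free set of size
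$\Omega(k^\sigma)$.} In particular, every $n$-vertex planar graph has a free set
of size $\Omega(n^{0.8})$. The numerical value of $\sigma$ is a classical open
problem, which we do not solve.

Instead of repairing a long dual cycle, we prepare the graph before choosing the
cycle. We fix an independent set and contract edges that avoid it. In the
resulting graph, either many of the fixed vertices have degree three, or most of
them can be replaced by weights on a small number of edges. The first case is
settled by the definition of $\sigma$. In the second case, the concentration of
the weights gains more than the reduction loses, because $\sigma<1$.

\subsection{Result 2}
The $W\times H$ {\em grid} consists of the integer points of $[0,W]\times[0,H]$.
De Fraysseix, Pach, and Pollack~\cite{FPP} drew every $n$-vertex plane graph on
the $(2n-4)\times(n-2)$ grid. Schnyder~\cite{Schnyder} reduced the grid to
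$(n-2)\times(n-2)$. Chrobak and Nakano~\cite{CN} achieved the optimal width of
about $\frac23n$, with a height of about $\frac83n$. Brandenburg~\cite{Brandenburg}
gave a grid of size about $\frac43n\times\frac23n$.

The lower bound has always come from nested triangles~\cite{DLT,FPP}, which force
both sides to be at least $\frac23n-O(1)$. It has been conjectured that they are
the worst case, i.e., that every plane graph has a drawing on the
$\ceiling{2n/3}\times\ceiling{2n/3}$ grid; see~\cite{MNN,NR}.

Theorem~\ref{thm:grid} shows that the conjecture is false. There is an $n$-vertex
plane triangulation that needs a side of length $3\floor{(n+1)/4}-2$, which
exceeds $\ceiling{2n/3}$ for $n=27$ and for all large $n$. Each upper bound above
provides a single grid for all $n$-vertex plane graphs. We raise the lower bound
on the area of such a grid from $\frac49n^2-O(n)$ to $\frac12n^2-O(n)$. We do not
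improve the upper bounds. We also leave open whether area $\frac49n^2+O(n)$
suffices when the shape of the grid may depend on the graph.

\subsection{Further applications}
Result~1 improves three other bounds (Corollary~\ref{cor:applications}).
(a) Pach and Tardos~\cite{PT} asked how many vertices can stay in place when a
placement of a planar graph is {\em untangled} into a drawing. We raise the bound
$\Omega(n^{1/4})$ of~\cite{Bose} to $\Omega(n^{0.4})$. The known upper bound is
$O(n^{0.4965})$~\cite{CTU}.
(b) The guaranteed size of {\em universal point subsets}~\cite{Angelini,Utility}
rises from $\Omega(\sqrt n)$ to $\Omega(n^{0.8})$.
(c) The number of vertices at which drawings of two planar graphs on a common
vertex set can be made to agree~\cite{Utility} rises from $\Omega(n^{1/4})$ to
$\Omega(n^{0.64})$.

\subsection{Organization of the paper}
Section~\ref{sec:two-sided} proves the combinatorial theorem behind Result~1.
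Section~\ref{sec:free} derives Result~1 and its applications.
Section~\ref{sec:grid}, which can be read independently, proves Result~2.

\section{Two-sided sets for triangulations}\label{sec:two-sided}
\subsection{Basics}
All graphs are simple. A {\em triangulation} is a plane graph with at least four
vertices in which every face, including the external one, is bounded by a
triangle. The duals of the triangulations are exactly the $3$-connected cubic
planar graphs. The neighbors of each vertex of a triangulation form a cycle
around it, called its {\em link}. Since planar graphs are $5$-degenerate, any $k$
vertices of a planar graph include an independent set of size at least $k/6$.

\begin{fact}[see~\cite{LYZ,GW}]\label{fact:sigma}
Every $3$-connected cubic graph with $N$ vertices has a cycle of length
$\Omega(N^{0.8})$, so $\sigma\ge0.8$. Moreover, $\sigma\le\log22/\log23<1$.
\end{fact}

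Let $G$ be a triangulation. A set of vertices is {\em connected} if it is
nonempty and induces a connected subgraph. A {\em bond} is a partition $(L,R)$ of
$V(G)$ into two connected sets. It {\em cuts} the edges and the faces that have
vertices in both $L$ and $R$. By planar duality, the faces and edges cut by a
bond form a cycle of the dual graph $G^*$, and every cycle of $G^*$ arises in this
way.

A {\em weighting} $w$ assigns a nonnegative integer to each edge of $G$. Let
$w(G)$ be the total weight, and let $b(G,w)$ be the largest total weight cut by a
bond. If $w(G)\ge1$, then $b(G,w)\ge1$, because $(\{v\},V(G)-\{v\})$ is a bond for
every vertex $v$.

A triangle of $G$ is {\em separating} if it does not bound a face. An edge is
{\em contractible} if it lies on no separating triangle. If $G$ has at least five
vertices, then contracting a contractible edge $e$ and merging the two resulting
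pairs of parallel edges yields a triangulation $G/e$. Separating triangles do not
cross one another, which gives the following standard decomposition.

\begin{fact}[see, e.g.,~\cite{Kant}]\label{fact:pieces}
Cut $G$ along all of its separating triangles, keeping a copy of each triangle on
both sides. The resulting {\em pieces} are triangulations without separating
triangles. Each separating triangle of $G$ is a face of exactly two pieces and is
their intersection. Joining every such pair of pieces gives a tree, in which the
pieces containing any given vertex form a subtree.
\end{fact}

The {\em ports} of a piece are its faces that are separating triangles of $G$.
Their number is the degree of the piece in the tree.

An independent set $S$ of $G$ is {\em two-sided} if there are disjoint connected
sets $L,R\subseteq V(G)-S$ such that every vertex of $S$ has a neighbor in $L$ and
a neighbor in $R$. Thus $S$ is the root set of a rooted $K_{2,|S|}$ minor, in the
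sense of B\"ohme and Mohar~\cite{BM}. Any single vertex is two-sided. For an
independent set $I$, let $t(G,I)$ be the largest size of a two-sided subset of
$I$. The goal of this section is to prove $t(G,I)=\Omega(|I|^\sigma)$.

\begin{lemma}\label{lem:basic}
Let $G$ be a triangulation, and let $I$ be an independent set of $G$.
\begin{enumerate}[(1)]
\item Every vertex of $G$ is incident to a contractible edge.
\item For any two-sided set $S$, the sets $L$ and $R$ can be chosen to partition
$V(G)-S$.
\item If $G$ has at least five vertices and $e$ is a contractible edge with no
endpoint in $I$, then $I$ is independent in $G/e$ and $t(G,I)\ge t(G/e,I)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $v$ lies on no separating triangle, then any edge at $v$ will do.
Otherwise, choose a separating triangle through $v$ and one of its two open sides
so that this side contains as few vertices as possible. Since the triangle does
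not bound a face, $v$ has a neighbor $u$ in this side. A separating triangle
through $uv$ would have a side that is contained in the chosen side and misses
$u$. Hence $uv$ is contractible.

(2) The link of a vertex $v\in S$ avoids $S$, so a path through $v$ can be
diverted along that link. Therefore $G-S$ is connected. While some vertex of
$G-S$ is outside $L\cup R$, one such vertex is adjacent to $L$ or $R$, and we add
it to that set.

(3) The contraction creates no edge between vertices of $I$. The preimages in $G$
of disjoint connected sets of $G/e$ are disjoint and connected, so a subset of $I$
that is two-sided in $G/e$ is two-sided in $G$.
\end{proof}

\subsection{Marked faces}
The definition of $\sigma$ concerns all faces of a triangulation. The repeated
substitution that is commonly used to bound shortness exponents~\cite{GW} extends
it to any set of marked faces.

\begin{lemma}\label{lem:faces}
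For any set $\Phi$ of $k$ faces of a triangulation $G$, some bond cuts at least
$k^\sigma/2$ faces of $\Phi$.
\end{lemma}
\begin{proof}
Let $N$ be the number of vertices of $G^*$, and let $q$ be the largest number of
members of $\Phi$ on a cycle of $G^*$. Since any two vertices of $G^*$ lie on a
common cycle, we have $q\ge\min\{k,2\}$. Thus we may assume $k\ge3$ and $q\ge2$.

Make one face of $\Phi$ external, and call the other $k-1$ faces of $\Phi$
{\em slots}. Let $G_1=G$. Obtain $G_{d+1}$ from $G$ by pasting a copy of $G_d$
into each slot, identifying the external triangle of the copy with the boundary
of the slot. Then $G_d$ is a triangulation with at least $(k-1)^d$ internal
faces. Let $\ell_d$ be the length of a longest cycle of $G_d^*$.

The internal faces of each copy of $G_d$ are joined to the rest of $G_{d+1}^*$ by
three edges. Hence a cycle of $G_{d+1}^*$ either stays inside one copy, or passes
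through each copy at most once. In the former case, its length is at most
$\ell_d$. In the latter case, shrinking the copies turns it into a cycle of
$G^*$, so it visits at most $q$ copies. Its path through a copy can be closed into
a cycle of $G_d^*$ through the external face, and so has fewer than $\ell_d$
vertices. It follows that $\ell_{d+1}\le N+q\ell_d$. With $\ell_1\le N$ and
$q\ge2$, this gives $\ell_d\le Nq^d$. By the definition of $\sigma$,
\[
  \sigma\le\liminf_{d\to\infty}\frac{\log(Nq^d)}{\log\,(k-1)^d}
        =\frac{\log q}{\log(k-1)}.
\]
Therefore $q\ge(k-1)^\sigma\ge k^\sigma/2$.
\end{proof}

\begin{lemma}\label{lem:three}
If an independent set $I$ of a triangulation $G$ contains $\lambda$ vertices of
degree three, then $t(G,I)\ge\lambda^\sigma/2$.
\end{lemma}
\begin{proof}
Since a single vertex is two-sided, we may assume $\lambda\ge3$. Delete the
$\lambda$ vertices. Each of them leaves behind its own triangular face. The
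remaining graph has at least three faces, so it is a triangulation. By
Lemma~\ref{lem:faces}, it has a bond $(L,R)$ that cuts at least
$\lambda^\sigma/2$ of the vacated faces. The vertices deleted from these faces
have neighbors in both $L$ and $R$.
\end{proof}

\subsection{The reduction}
The next lemma is the key step. It says that, when few vertices of $I$ can be
brought to degree three, the others behave like weights on a small triangulation.

\begin{lemma}\label{lem:reduction}
Let $I$ be a nonempty independent set of a triangulation $G$. There are an
integer $\lambda\ge1$, a triangulation $G'$ with $|V(G')|\le|V(G)|$, and a
weighting $w'$ of $G'$ such that
\begin{enumerate}[(1)]
\item $t(G,I)\ge\lambda^\sigma/2$;
\item $G'$ has at most $36\lambda$ edges, and $|I|-12\lambda\le w'(G')\le|I|$; and
\item $t(G,I)\ge b(G',w')$.
\end{enumerate}
\end{lemma}
\begin{proof}
As long as there are at least five vertices, contract any contractible edge with
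no endpoint in $I$. By Lemma~\ref{lem:basic}(3), it suffices to prove the lemma
for the final graph, which we again call $G$. If $G=K_4$, then $|I|=1$, and we
take $\lambda=1$, $G'=G$, and $w'=0$. Otherwise,
\begin{equation}\label{eq:star}
  \text{every contractible edge of $G$ has an endpoint in $I$.}
\end{equation}

Let $P$ be a piece of $G$ with $d$ ports. Suppose that an edge $uv$ of $P$ lies on
a separating triangle of $G$. By Fact~\ref{fact:pieces}, the pieces containing
both $u$ and $v$ form a subtree with at least two nodes, so $uv$ lies on a port of
$P$. Together with~(\ref{eq:star}), this gives:
\begin{equation}\label{eq:port}
  \text{every edge of $P$ with no endpoint in $I$ lies on a port of $P$.}
\end{equation}
Every face of $P$ has such an edge, since $I$ is independent. Thus every face of
$P$ is a port or shares an edge with a port. It follows that $P$ has at most $4d$
faces, and hence at most $2d+2$ vertices. In particular, $d\ge1$. Let $\lambda$ be
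the number of pieces with $d=1$, i.e., the number of leaves of the tree.

\paragraph{Statement 1}
A piece with one port is $K_4$. Its vertex $v$ off the port lies in no other
piece, so $v$ has degree three in $G$. The three edges at $v$ are not on the port.
By~(\ref{eq:port}) and the independence of $I$, we have $v\in I$. Different leaves
give different vertices, so Statement~1 follows from Lemma~\ref{lem:three}.

\paragraph{Statement 2}
Call a piece with two ports a {\em middle piece}. It has at most six vertices and
no separating triangle, so it is $K_4$ or the octahedron. An independent set of
the octahedron is contained in a pair of opposite vertices. The four edges that
avoid this pair lie on pairwise different faces, and so by~(\ref{eq:port}) an
octahedron has at least four ports. Hence every middle piece is $K_4$.

Write the vertices of a middle piece as $x,x',y,z$, where the ports are $xyz$ and
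$x'yz$. We call $xx'$ the {\em axis} of the piece. The axis is on neither port, so
one of $x$ and $x'$ belongs to $I$. Therefore $y,z\notin I$.

The pieces with $d\ge3$ satisfy $\sum(d-2)=\lambda-2$ and $2d+2\le8(d-2)$. Hence
the pieces that are not middle pieces have at most
$4\lambda+8(\lambda-2)\le12\lambda$ vertices in total. Let $J$ consist of the
vertices of $I$ that lie only in middle pieces. We have $|J|\ge|I|-12\lambda$.

Let $v\in J$. In each piece containing $v$, the vertex $v$ is an endpoint of the
axis, and so lies on exactly one port. Every node of the subtree of pieces
containing $v$ thus has degree one in that subtree. Hence the subtree consists of
two adjacent pieces,
\[
  \{x_v,v,y_v,z_v\}\quad\text{and}\quad\{x'_v,v,y_v,z_v\},
\]
with axes $x_vv$ and $x'_vv$ and common port $vy_vz_v$. In particular, the
neighbors of $v$ in $G$ are exactly $x_v$, $x'_v$, $y_v$, and $z_v$.

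Let $G'$ be obtained by contracting the axes of all middle pieces, one at a time.
To see the effect of one contraction, remove a middle piece $\{x,x',y,z\}$ from
the tree. The unions of the pieces in the two remaining subtrees are
triangulations, with faces $xyz$ and $x'yz$ respectively, that share only the edge
$yz$. The current graph consists of these two triangulations and the edge $xx'$.
Contracting $xx'$ glues them along those two faces. The result is a triangulation
with the same pieces, except that this middle piece has disappeared. Every port
is mapped onto a port.

Consequently, $G'$ is a triangulation with at most $12\lambda$ vertices and at
most $36\lambda$ edges, and each edge $y_vz_v$ is mapped onto an edge of $G'$. Let
$w'(e)$ be the number of vertices $v\in J$ such that $y_vz_v$ is mapped onto $e$.
Then $w'(G')=|J|$, which proves Statement~2.

\paragraph{Statement 3}
Take a bond of $G'$ that cuts weight $b(G',w')$. Its preimage is a bond $(L,R)$ of
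$G$ that cuts no axis. Let $S$ consist of the vertices $v\in J$ such that $(L,R)$
cuts $y_vz_v$. Then $|S|=b(G',w')$.

Let $v\in S$. Both $x_v$ and $x'_v$ are on the same side as $v$. So is exactly one
of $y_v$ and $z_v$, say $y_v$. The neighbors of $v$ on its own side therefore form
the path $x_v,y_v,x'_v$, which avoids $I$. It follows that $L-S$ and $R-S$ are
connected. One of them contains $y_v$ and the other contains $z_v$. Hence $S$ is
two-sided.
\end{proof}

\subsection{Weighted bonds}
Lemma~\ref{lem:reduction} bounds two-sided sets in terms of weighted bonds. We now
bound weighted bonds in terms of two-sided sets, and close the loop by an extremal
argument.

\begin{lemma}\label{lem:weighted}
There is a constant $\rho_0>0$ such that $b(G,w)\ge\rho_0\,w(G)^\sigma$ for every
triangulation $G$ and every weighting $w$ of $G$.
\end{lemma}
\begin{proof}
Since $\sigma<1$, we can choose positive integers $j_1$ and $j_2$ with
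\[
  j_1^{1-\sigma}>2\qquad\text{and}\qquad
  j_2^{1-\sigma}\,(\delta/4)^\sigma>1,\qquad\text{where }\delta=\frac1{36j_1}.
\]
We prove the lemma with $\rho_0=\delta/(288j_2)$.

Fix an integer $N\ge4$. Call a pair $(G,w)$ {\em admissible} if $|V(G)|\le N$ and
$1\le w(G)\le N$. There are finitely many admissible pairs up to isomorphism. Let
$\rho>0$ be the minimum of $b(G,w)/w(G)^\sigma$ over them. Since $N$ is arbitrary,
it suffices to show $\rho\ge\rho_0$.

We first record that concentrated weights are favorable. Let $(G',w')$ be
admissible, and let $j$ be a positive integer with $j\,|E(G')|\le w'(G')/2$. The
weighting $w''=\floor{w'/j}$ has total weight at least
$(w'(G')-j\,|E(G')|)/j\ge w'(G')/(2j)\ge1$, so $(G',w'')$ is admissible. Therefore
\begin{equation}\label{eq:group}
  b(G',w')\ \ge\ j\,b(G',w'')\ \ge\ \rho\,j^{1-\sigma}\bigl(w'(G')/2\bigr)^\sigma.
\end{equation}

Among the admissible pairs attaining $\rho$, choose $(G,w)$ with the smallest
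number $n$ of vertices. Let $k=w(G)$, so that $b(G,w)=\rho k^\sigma$. If
$j_1|E(G)|\le k/2$, then~(\ref{eq:group}) gives $b(G,w)>\rho k^\sigma$. Hence
$j_1|E(G)|>k/2$, and so
\[
  n>|E(G)|/3>k/(6j_1).
\]
If $n=4$, then $\rho\ge1/k>1/(24j_1)\ge\rho_0$. The rest of the proof assumes
$n\ge5$.

Every contractible edge $e$ of $G$ has positive weight. Otherwise, contract $e$
and add up the weights of merged edges. The total weight is unchanged, and the
preimage of each bond of $G/e$ is a bond of $G$ that cuts the same weight. This
contradicts the choice of $(G,w)$. By Lemma~\ref{lem:basic}(1), every vertex $v$
is thus incident to an edge $e_v$ of positive weight.

Let $I$ be an independent set of $G$ with $|I|\ge n/6\ge\delta k$. We claim that
\begin{equation}\label{eq:back}
  \rho k^\sigma=b(G,w)\ge t(G,I).
\end{equation}
Let $S\subseteq I$ be two-sided, and let $L$ and $R$ partition $V(G)-S$ as in
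Lemma~\ref{lem:basic}(2). For each $v\in S$, the other endpoint of $e_v$ lies in
one of $L$ and $R$. Add $v$ to the other set. Since $v$ has a neighbor in both
sets, the result is a bond. It cuts the $|S|$ distinct edges $e_v$ with $v\in S$,
which proves~(\ref{eq:back}).

Let $\lambda$, $G'$, and $w'$ be given by Lemma~\ref{lem:reduction} for $G$ and
$I$. Assume for a contradiction that $\lambda\le\delta k/(144j_2)$. Then
\[
  w'(G')\ge\delta k-12\lambda\ge\delta k/2
  \qquad\text{and}\qquad
  j_2|E(G')|\le36j_2\lambda\le\delta k/4\le w'(G')/2.
\]
Since $|V(G')|\le n$ and $w'(G')\le|I|\le n$, the pair $(G',w')$ is admissible. By
Lemma~\ref{lem:reduction}(3) and~(\ref{eq:group}),
\[
  t(G,I)\ge b(G',w')\ge\rho\,j_2^{1-\sigma}(\delta k/4)^\sigma>\rho k^\sigma,
\]
contrary to~(\ref{eq:back}). Therefore $\lambda>\delta k/(144j_2)$. Now
(\ref{eq:back}) and Lemma~\ref{lem:reduction}(1) give
\[
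  \rho\ \ge\ \frac{\lambda^\sigma}{2k^\sigma}
      \ \ge\ \frac12\left(\frac{\delta}{144j_2}\right)^{\sigma}\ \ge\ \rho_0,
\]
as required.
\end{proof}

\begin{theorem}\label{thm:two-sided}
There is a constant $\rho_1>0$ such that every independent set $I$ of every
triangulation contains a two-sided set of size at least $\rho_1|I|^\sigma$.
\end{theorem}
\begin{proof}
We may assume that $I$ is nonempty. Apply Lemma~\ref{lem:reduction}. If
$\lambda\ge|I|/24$, then $t(G,I)\ge(|I|/24)^\sigma/2$. Otherwise
$w'(G')\ge|I|/2$, and Lemma~\ref{lem:weighted} gives
$t(G,I)\ge b(G',w')\ge\rho_0(|I|/2)^\sigma$. Thus
$\rho_1=\min\{1/48,\rho_0/2\}$ suffices.
\end{proof}

\section{Free sets for planar graphs}\label{sec:free}
This section turns two-sided sets into free sets. We use the following
consequence of the characterization of collinear sets by Da Lozzo {\em et
al.}~\cite{DaLozzo} and of the theorem that collinear sets are free~\cite{DFGMR}.

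\begin{fact}[see~\cite{DaLozzo,DFGMR,Survey}]\label{fact:curve}
Let $\gamma$ be a simple closed curve that passes through the external face of a
plane graph $G$ and meets each edge of $G$, endpoints included, in at most one
point. Then the vertices on $\gamma$ form a free set of $G$.
\end{fact}

The rerouting in the next proof is the one that Dujmovi\'c and Morin~\cite{DM}
use for faces that are ``caressed'' by a dual cycle.

\begin{lemma}\label{lem:free}
Every two-sided set $S$ of a triangulation $G$ is free.
\end{lemma}
\begin{proof}
Let $L$ and $R$ partition $V(G)-S$ as in Lemma~\ref{lem:basic}(2). For each
$v\in S$, the neighbors of $v$ in $R$ are consecutive on the link of $v$.
Otherwise, $v$ would have neighbors $x,y,x',y'$ in this cyclic order with
$x,x'\in L$ and $y,y'\in R$. A cycle formed by $v$ and a path in $L$ from $x$ to
$x'$ would then separate $y$ from $y'$, although $R$ is connected.

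The partition $(L\cup S,R)$ is a bond. Draw the corresponding cycle of $G^*$ as a
simple closed curve $\gamma$. It avoids all vertices, crosses each cut edge once,
and meets no other edge.

For $v\in S$, let $y_1,\ldots,y_r$ be the neighbors of $v$ in $R$, in order along
the link. Let $x,x'\in L$ be the link vertices that precede $y_1$ and follow
$y_r$, where possibly $x=x'$. Within the faces around $v$, the curve consists of a
single arc, which enters through $xy_1$, crosses $vy_1,\ldots,vy_r$, and leaves
through $y_rx'$. Replace this arc by one with the same endpoints that runs through
the face $vxy_1$ to $v$, and then through the face $vy_rx'$.

Since $S$ is independent, the replacements for different vertices take place in
different faces. The new curve is simple and contains $S$. It meets an edge at
$v\in S$ only in $v$, and any other edge at most once. Make any face visited by
the curve external, and apply Fact~\ref{fact:curve}.
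\end{proof}

\begin{theorem}\label{thm:free}
There is a constant $c>0$ such that every set $X$ of vertices of a planar graph
contains a free set of size at least $c|X|^\sigma\ge c|X|^{0.8}$. The exponent
$\sigma$ cannot be replaced by any larger number.
\end{theorem}
\begin{proof}
Extend the graph to a triangulation $G$ by adding edges and, if there are fewer
than four vertices, further vertices. A drawing of $G$ contains a drawing of the
original graph. The set $X$ contains an independent set of $G$ of size at least
$|X|/6$. By Theorem~\ref{thm:two-sided} and Lemma~\ref{lem:free}, the first
statement holds with $c=\rho_1/6$.

The second statement is due to Ravsky and Verbitsky~\cite{RV}, and we include the
short argument. If a triangulation $G$ has a free set of size $s$, then some
drawing of $G$ has $s$ vertices on a horizontal line. Each of them has a neighbor
off the line. By symmetry, at least $s/2$ of them have a neighbor above the line.
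A parallel line slightly higher avoids all vertices and crosses at least $s/2$
edges. The internal faces and their union are triangles, so this line traces a
cycle of $G^*$ of length at least $s/2$. For every $\varepsilon>0$, the definition
of $\sigma$ gives arbitrarily large $n$-vertex triangulations whose duals have no
cycle longer than $(2n)^{\sigma+\varepsilon}$. Their free sets have size
$O(n^{\sigma+\varepsilon})$.
\end{proof}

The deductions in the next corollary are the standard ones~\cite{Bose,Utility}.
They use the fact that subsequences and reversals of free sequences are free.

\begin{corollary}\label{cor:applications}
Let $G$ and $G'$ be planar graphs on the same set of $n$ vertices.
\begin{enumerate}[(a)]
\item For any placement of the vertices at distinct points, some drawing of $G$
leaves $\Omega(n^{\sigma/2})$ vertices in place.
\item For any set $P$ of at most $cn^\sigma$ points, some drawing of $G$ has a
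vertex at every point of $P$.
\item There are drawings of $G$ and $G'$ that agree on $\Omega(n^{\sigma^2})$
vertices.
\end{enumerate}
These three exponents are at least $0.4$, $0.8$, and $0.64$, respectively.
\end{corollary}
\begin{proof}
Theorem~\ref{thm:free} gives a free sequence $S$ of $G$ of length at least
$cn^\sigma$. For (a) and (b), rotate the plane so that the given points have
distinct $x$-coordinates. Then (b) is immediate. For (a), the Erd\H{o}s--Szekeres
theorem gives a subsequence of $S$ of length at least $\sqrt{|S|}$ whose
$x$-coordinates are monotone. These vertices can stay in place.

For (c), apply Theorem~\ref{thm:free} to $G'$ with $X=S$, obtaining a free
sequence $S'$ of $G'$ of length at least $c|S|^\sigma$. Place each vertex of $S'$
at $(i,j)$, where $i$ is its position in $S$ and $j$ is its position in $S'$. This
placement extends to a drawing of $G$. After exchanging the two coordinate axes,
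we see that it also extends to a drawing of $G'$.
\end{proof}

\section{Grids for plane graphs}\label{sec:grid}
This section proves Result~2. The construction combines the nested triangles
of~\cite{DLT,FPP} with a copy of $K_{2,m}$, whose resistance to small drawings was
studied by Biedl, Chan, and L\'opez-Ortiz~\cite{BCL}.

For integers $r\ge1$ and $m\ge0$, define a plane graph $T_{r,m}$ with $3r+m$
vertices as follows.
\begin{enumerate}[Step 1.]
\item Take vertex-disjoint triangles $C_1,\ldots,C_r$, with $C_i$ inside
$C_{i+1}$ for each $i<r$. Triangulate the region between each two consecutive
triangles by six edges. Let $a$, $a'$, and $u_0$ be the vertices of $C_r$.
\item For $j=1,\ldots,m$, add a vertex $u_j$ in the external face and join it to
$a$, $a'$, and $u_{j-1}$, so that the new external triangle is $aa'u_j$.
\end{enumerate}
All faces of $T_{r,m}$ are triangles, and $u_{j-1}$ lies inside $aa'u_j$ for each
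$j\ge1$.

\begin{lemma}\label{lem:grid}
If $T_{r,m}$ has a drawing on the $W\times H$ grid, then
\[
  \min\{W,H\}\ge2r-1\qquad\text{and}\qquad
  \max\{W,H\}\ge\min\{2r-1+m,\ 3r-2\}.
\]
\end{lemma}
\begin{proof}
The triangle $C_i$ is drawn in the interior of $C_{i+1}$. Hence every nonzero
linear function $\varphi$ with integer coefficients satisfies
\begin{equation}\label{eq:nest}
  \max_{C_{i+1}}\varphi\ \ge\ 1+\max_{C_i}\varphi.
\end{equation}
Let $p$ and $q$ be the width and the height of the bounding box of $C_r$. The
triangle $C_1$ has width and height at least one. Applying~(\ref{eq:nest}) to
$\pm x$ and $\pm y$ gives $p,q\ge2r-1$, which proves the first inequality. For the
second, there are two cases.

\paragraph{Case 1: $u_0$ lies on the boundary of the bounding box of $C_r$.}
By symmetry, assume $x(u_0)\ge\max\{x(a),x(a')\}$. Since $u_0$ is interior to the
triangle $aa'u_1$, some corner of that triangle has a larger $x$-coordinate than
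$u_0$. This corner must be $u_1$. Repeating the argument gives
$x(u_j)\ge x(u_{j-1})+1$ for each $j$. Hence $W\ge p+m\ge2r-1+m$.

\paragraph{Case 2: $u_0$ lies in the interior of the bounding box of $C_r$.}
Then $a$ and $a'$ are opposite corners of the box. After a translation and
reflections in the coordinate axes, we may assume that they are $(p,0)$ and
$(0,q)$, and that $u_0$ lies below the line through them. For a triangle $C$,
define
\[
  \mu(C)=\max_C(x+y)+\max_C(-x)+\max_C(-y).
\]
Every point of $C_r$ satisfies $x\ge0$, $y\ge0$, and $x/p+y/q\le1$. Hence
$\mu(C_r)\le\max\{p,q\}$. On the other hand, $\mu(C_1)$ is a positive integer,
and~(\ref{eq:nest}) gives $\mu(C_{i+1})\ge\mu(C_i)+3$. Therefore
$\max\{W,H\}\ge\max\{p,q\}\ge3r-2$.
\end{proof}

\begin{theorem}\label{thm:grid}
For each $n\ge4$, there is an $n$-vertex plane triangulation whose drawings on a
$W\times H$ grid require $\max\{W,H\}\ge3\floor{\frac{n+1}{4}}-2$. Moreover, if
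all $n$-vertex plane graphs have drawings on the $W\times H$ grid, then
$WH\ge\frac12n^2-O(n)$.
\end{theorem}
\begin{proof}
Let $r=\floor{\frac{n+1}{4}}$ and $m=n-3r$. Then $m\ge r-1$, so the first
statement follows from Lemma~\ref{lem:grid}. Applying the lemma with
$r=\floor{n/3}$ and $m=n-3r$ shows that a grid for all $n$-vertex plane graphs
also has $\min\{W,H\}\ge2\floor{n/3}-1$. Multiplying the two bounds gives the
second statement.
\end{proof}

For example, $T_{7,6}$ has $27$ vertices and needs a side of length $19$, whereas
the conjectured grid is $18\times18$.

\end{document}
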